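\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\be}{\mathbf{e}}
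\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\We}{\widetilde{W}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{On the characters of simple modules for rational Cherednik algebras in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the characters of the graded simple modules of the rational Cherednik algebra of $G(m,1,n)$ at $t=1$, in large characteristic $p$ and for parameters in $\F_p$. These are the most singular parameters: all the simple modules lie in one block. The answer is an analogue of Lusztig's character formula. The multiplicities in Verma modules are the values at $1$ of polynomials that satisfy an elementary recursion and depend only on the alcove of the parameter. For the symmetric group this settles every parameter. We also show that the Yoneda algebra of the simple modules is Koszul. Both results come from a positivity theorem for the grading on a Coulomb branch category, which we prove using Hilbert schemes of points on spectral curves.
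\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $W$ a reflection group of order prime to $p$. Over $k$, the rational Cherednik algebra \cite{EG} at $t=1$ is finite over its centre \cite{BFG}, \cite{BrC}. Each irreducible representation $\lambda$ of $W$ gives a finite dimensional graded simple module $L(\lambda)$, and these are the simple modules of the restricted algebra. The basic problem is to find their characters. For reductive Lie algebras and large $p$, the corresponding problem is solved by Lusztig's formulas \cite{AJS}, \cite{BeM}.

For $W=G(m,1,n)$, Bellamy and Martino \cite{BM} found the blocks of the restricted algebra. They showed that the centre is smooth away from an explicit union of hyperplanes, and computed the Poincar\'e polynomial of $L(\lambda)$ in the smooth case. At the opposite extreme are the parameters in $\F_p$, for which there is a single block. For $S_n$ these are all the singular parameters.

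Much is known about the structure of the category at such parameters. It is related to the Hilbert scheme \cite{BFG}, it has a periodic highest weight structure \cite{Los}, and it has a graded presentation \cite{We2}. To our knowledge, however, the characters were known only for special modules and in small rank; see \cite{Lat}, \cite{BB} and \cite{Zha}. In this article we compute them for all $m$ and $n$.

\subsection{}\label{main}
Let $\sH$ be the rational Cherednik algebra of $W=G(m,1,n)$ acting on $V=k^n$, where $n\ge2$. Its parameters $\kappa,a_0,\dots,a_{m-1}$ are defined in \ref{defH}. We assume that $p>\max(m,n)$, that all the parameters lie in $\F_p$, and that $\kappa\neq0$. (For $\kappa=0$, the algebra is the wreath product of a rank one algebra with $S_n$.) Put $N=mp$ and choose integers $c,h_0,\dots,h_{m-1}$ with
\[
c\equiv0,\quad h_l\equiv l \pmod m,\qquad\qquad c\equiv-m\kappa,\quad h_l\equiv a_l\pmod p .
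\]
Set $\theta=c/N$, $\theta_l=h_l/N$ and $\bth=(\theta,\theta_0,\dots,\theta_{m-1})$.

The irreducible $W$-modules are indexed by the multipartitions $\lambda=(\lambda^0,\dots,\lambda^{m-1})$ of $n$. A box $b$ in row $i$ and column $j$ of $\lambda^l$ has \emph{content} $\ct(b)=\theta_l+(j-i)\theta$. A \emph{label} is a pair $\tau=(\lambda,d)$ with $d\in\Z$. Its \emph{height} is $\hgt(\tau)=d+\sum_b\ct(b)$. Let $\Delta(\tau)$ be the Verma module generated by $\lambda$ in degree $N\hgt(\tau)$, and let $L(\tau)$ be its graded simple quotient.

In section \ref{basics} we write down a unitriangular matrix $\sT$ over $\Z[v,v^{-1}]$, indexed by labels. Its entries count points in polyhedral cones. There is a unique factorization $\sT=\sB\sD$ into unitriangular matrices such that $\sB$ is invariant under $v\mapsto v^{-1}$ and the off-diagonal entries of $\sD$ lie in $v\Z[v]$.

\begin{thm}
There is a number $p_0=p_0(m,n)$ such that the following holds for all $p>p_0$ and all parameters as above. The polynomials $\sD_{\sigma\tau}$ have non-negative coefficients, and
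\[
[\Delta(\tau):L(\sigma)]=\sD_{\sigma\tau}(1).
\]
\end{thm}

The matrix $\sD$ depends only on the alcove containing $\bth$, in the sense of \ref{walls}. Let $n_{\sigma\tau}$ be the entries of $\sD(1)^{-1}$, and write $\ch$ for the graded $W$-character.

\begin{cor}
For $p>p_0$ and fixed $\tau$, only finitely many $n_{\sigma\tau}$ are non-zero, and
\[
\ch L(\tau)=\sum_{\sigma=(\mu,d)}n_{\sigma\tau}\,q^{N\hgt(\sigma)}\,[\mu]\cdot\ch k[V],\qquad
\dim L(\tau)=\frac{(-N)^n}{n!}\sum_{\sigma=(\mu,d)}n_{\sigma\tau}\dim(\mu)\hgt(\sigma)^n .
\]
\end{cor}

\subsection{}\label{koszulintro}
The variable $v$ records a second grading, which is not visible in the defining relations of $\sH$. This grading is Koszul.

\begin{thm}
Let $p>p_0$ and $L=\bigoplus_\lambda L(\lambda)$. Then $\Ext^\bullet_{\sH}(L,L)$ is a Koszul algebra.
\end{thm}

For Lie algebras, theorems of this kind are due to Bezrukavnikov and Mirkovi\'c \cite{BeM}. Conjectures of Bezrukavnikov--Okounkov and of Hikita predict analogues for symplectic resolutions; see \cite{Hik}. The involution in those conjectures is defined using stable envelopes. Ours is combinatorial, and we do not compare the two.

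\begin{rem}
For $S_n$, the remaining parameters $\kappa=0$ and $\kappa\notin\F_p$ are covered by \cite[\S6]{BM}. For $m>1$ there are singular parameters outside $\F_p$, which we do not treat. We give no explicit value for $p_0$.
\end{rem}

\subsection{}
The second grading comes from Webster's description \cite{We1}, \cite{We2}, \cite{We3} of weight modules by a category $\cR$ of convolution classes, which extends the Coulomb branch of \cite{BFN}. We rederive the case that we need. Once the grading is known to be positive, the characters can be found as in the Lascoux--Leclerc--Thibon algorithm, cf.\ \cite{KN}.

The new ingredient is this positivity, Theorem \ref{pos}. The decomposition theorem does not apply directly to $\cR$, which is defined by infinite dimensional correspondences. We therefore filter $\cR$ and realize each layer on a smooth family of Hilbert schemes of spectral curves. The layers are linked by moving points away from the origin, and the semismallness of the Hilbert--Chow morphism then allows an induction. This is modelled on the study of quasi-map spaces in \cite{Kuz} and \cite{BFGM}. The relation between this Coulomb branch and Hilbert schemes of curves appears in \cite{GK}.

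\subsection{}
Section \ref{basics} contains the combinatorics, and section \ref{coulomb} constructs $\cR$. In section \ref{cherednik} we compare $\cR$ with $\sH$ and grade the Verma modules. Positivity is proved in section \ref{positivity}. The results stated above are deduced in section \ref{characters}.

\section{Basics}\label{basics}

\subsection{Walls}\label{walls}
Call $\bth\in\R^{m+1}$ \emph{regular} if
\[
j\theta\notin\Z\quad(1\le j\le n),\qquad\qquad \theta_l-\theta_{l'}+j\theta\notin\Z\quad(l\ne l',\ |j|<n).
\]
An \emph{alcove} is a connected component of the set of regular points. The point $\bth$ of \ref{main} is regular, as one sees by reducing modulo $p$ and modulo $m$.

Fix a regular $\bth$. We use two families of affine functions of $\xi\in\R^n$. For $i\ne j$ and $r\in\Z$, the \emph{roots} are the functions $\alpha=\xi_i-\xi_j+r$, and the \emph{matter functions} $\beta$ are
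\[
\xi_i-\xi_j-\theta+r,\qquad\theta_0-\xi_i+r,\qquad\xi_i-\theta_l+r\quad(1\le l<m).
\]
Their zero sets are the \emph{root walls} and the \emph{matter walls}. Distinct matter functions have distinct walls, and none of these is a root wall. A point on no wall is \emph{generic}, and the components of the set of generic points are \emph{chambers}.

Both families are stable under $\We=S_n\ltimes\Z^n$. Let $Q\subset\Z^n$ be the lattice of vectors with sum zero and put $\Wa=S_n\ltimes Q$. For generic $\xi,\eta$ define
\[
\sd(\xi,\eta)=\#\{\text{matter walls separating }\xi,\eta\}-2\,\#\{\text{root walls separating }\xi,\eta\}.
\]
The contributions of the walls parallel to $\xi_i=\xi_j$ cancel up to a bounded error. Hence
\begin{equation}\label{growth}
\sd(\xi,\eta)=m\|\xi-\eta\|_1+O(1).
\end{equation}

\subsection{Cones}\label{cones}
Number the boxes of each multipartition once and for all, so that a point of $\R^n$ is a filling of the boxes by real numbers. For $\tau=(\lambda,d)$ let $o_\tau=(\ct(b))_b+d\be_1$, where $\be_1=(1,0,\dots,0)$, and let
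\[
C_\tau=o_\tau+\{\text{positive fillings of $\lambda$ that increase strictly along rows and columns}\}.
\]
The facets of this cone lie in matter walls.

By regularity, a wall through $o_\tau$ is given by one of two kinds of condition on the filling. Either an entry on a main diagonal vanishes, or two entries on equal or adjacent diagonals of one component are equal. No such wall meets $C_\tau$. So the points of $C_\tau$ near $o_\tau$ lie in a single chamber. Choose such a point $\xi_\tau$, with $\xi_{(\lambda,d)}=\xi_{(\lambda,0)}+d\be_1$.

\begin{defn}
For labels $\sigma$ and $\tau$, put
\[
\sT_{\sigma\tau}=\sum_{\xi\in C_\tau\cap\Wa\xi_\sigma}v^{\sd(\xi_\tau,\xi)}.
\]
\end{defn}

The sum is finite, because $\Wa$ preserves the sum of the coordinates.

\begin{lem}
We have $\sT_{\tau\tau}=1$. If $\sigma\ne\tau$ and $\sT_{\sigma\tau}\ne0$, then $\hgt(\sigma)>\hgt(\tau)$. The matrix $\sT$ depends only on the alcove of $\bth$.
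\end{lem}

\begin{proof}
If $w\xi_\sigma\in C_\tau$, then $wo_\sigma$ lies in the closure of $C_\tau$. So $\hgt(\sigma)\ge\hgt(\tau)$, with equality only if $wo_\sigma=o_\tau$.

The contents modulo $\Z$ determine a multipartition: by regularity, those of $\lambda^l$ form the maximal $\theta$-string through $\theta_l$. Equality of heights therefore forces $\sigma=\tau$. Then $w$ permutes the entries of the filling within each diagonal. These entries increase along the diagonal, so $w=1$.

Finally, the value of a root or matter function at $wo_\sigma$ either vanishes identically in $\bth$ or has constant sign on each alcove. This gives the last claim.
\end{proof}

\subsection{The recursion}\label{recursion}
Unitriangularity will always refer to height, as in Lemma \ref{cones}. For $\hgt(\sigma)>\hgt(\tau)$, the equation $\sT=\sB\sD$ reads
\[
\sB_{\sigma\tau}+\sD_{\sigma\tau}=\sT_{\sigma\tau}-\sum_{\hgt(\tau)<\hgt(\tau')<\hgt(\sigma)}\sB_{\sigma\tau'}\sD_{\tau'\tau}.
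\]
The sum is finite. Every Laurent polynomial is uniquely the sum of one invariant under $v\mapsto v^{-1}$ and one in $v\Z[v]$. So $\sB$ and $\sD$ exist and are unique. They are supported on the partial order generated by the relation $\sT_{\sigma\tau}\ne0$, and hence they too depend only on the alcove.

\begin{example}
Take $W=S_3$, $\theta_0=0$ and $\tau=((3),0)$.

Let $0<\theta<\frac13$ and $\sigma=((2,1),1)$. One point contributes to $\sT_{\sigma\tau}$. It lies near $(0,\theta,1-\theta)$, and only the wall $\xi_3-\xi_1=1-\theta$ separates it from $\xi_\tau$. One gets $\sD_{\sigma\tau}=\sT_{\sigma\tau}=v$. This corresponds to a singular copy of the reflection representation in degree $p(1-3\theta)$ of $k[V]$.

Now let $-\frac13<\theta<0$ and $\sigma=((2,1),0)$. Again one point contributes, near $(0,\theta,-\theta)$. Four matter walls and two root walls separate it from $\xi_\tau$. One gets $\sT_{\sigma\tau}=1$ and $\sD_{\sigma\tau}=0$.
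\end{example}

\section{The Coulomb category}\label{coulomb}

\subsection{Definition}\label{defR}
Let $\cO=\C[[z]]$, $F=\C((z))$ and $G=\{g\in GL_n(F)\mid\det g\in\cO^\times\}$. A generic point $\xi$ defines a filtration of $F^n$ by the lattices
\[
\Lambda_\xi(r)=\bigoplus_iz^{\lceil r-\xi_i\rceil}\cO,\qquad r\in\R .
\]
Its stabilizer $I_\xi\subset G$ is an Iwahori subgroup. Consider tuples $\nu=(\gamma,\varphi,f_1,\dots,f_{m-1})$ with $\gamma\in\End(F^n)$, $\varphi\in(F^n)^*$ and $f_l\in F^n$. Let $E_\xi$ be the lattice of tuples satisfying
\[
\gamma\Lambda_\xi(r)\subset\Lambda_\xi(r+\theta)\ \text{ for all }r,\qquad\varphi(\Lambda_\xi(\theta_0))\subset z\cO,\qquad f_l\in\Lambda_\xi(\theta_l).
\]
The monomials of non-zero torus weight in $E_\xi$ correspond to the matter functions that are positive at $\xi$. We lift $w\in\Wa$ to a monomial matrix taking $\Lambda_\xi$ to $\Lambda_{w\xi}$. Define stacks
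\[
\cN_\xi=[E_\xi/I_\xi],\qquad\cX_{\eta\xi}=\bigl[\{(gI_\xi,\nu)\in G/I_\xi\times E_\eta\mid\nu\in gE_\xi\}/I_\eta\bigr].
\]
Thus $\cX_{\eta\xi}$ classifies tuples compatible with two filtrations, and it maps to both $\cN_\eta$ and $\cN_\xi$.

Let $\cN_{\eta,a}$ be the quotient of $E_\eta/z^aE_\eta$ by the group $I_\eta$ taken modulo $z^a$. It is a smooth stack of finite type. Over each Schubert variety in $G/I_\xi$, the map $\cX_{\eta\xi}\to\cN_\eta$ is the pull-back of a projective morphism to $\cN_{\eta,a}$, for $a\gg0$. All cohomology is computed on such truncations.

For $h:X\to Y$ write $H^i(X\to Y)=H^i(X,h^!\Z)$. These are the bivariant groups of \cite{FM}. They have products, proper push-forwards, and pull-backs under arbitrary base change, and these operations are compatible with each other. Put
\[
\cR(\xi,\eta)=H^\bullet(\cX_{\eta\xi}\to\cN_\eta),
\]
the direct limit over Schubert varieties. To compose an element of $\cR(\xi,\eta)$ with one of $\cR(\eta,\eta')$, pull back the first along $\cX_{\eta'\eta}\to\cN_\eta$, multiply by the second, and push forward to $\cX_{\eta'\xi}$. This defines a category $\cR$ whose objects are the generic points. It is a form of the extended category of \cite{We3}. For a field $\Bbbk$ put $\cR_\Bbbk=\cR\otimes\Bbbk$.

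\subsection{A basis}\label{basis}
Let $S=\Z[t_1,\dots,t_n]$ be the torus equivariant cohomology of a point. We regard the linear parts $\bar\alpha$, $\bar\beta$ of roots and matter functions as elements of $S$. The group $\Wa$ acts on $S$ through $S_n$. We call the following elements of $\Frac(S)\rtimes\Wa$ \emph{elementary morphisms} $\xi\to\eta$.
\begin{enumerate}
\item The element $w\in\Wa$, if $w\xi$ and $\eta$ lie in the same chamber.
\item If a matter wall $\beta=0$ is the only wall separating $\xi$ and $\eta$: the element $\bar\beta$ when $\beta(\eta)>0$, and the element $1$ when $\beta(\eta)<0$.
\item If a root wall $\alpha=0$ is the only wall separating $\xi$ and $\eta$: the element $\bar\alpha^{-1}(1-s_\alpha)$.
\end{enumerate}
Given $\xi$, $\eta$ and $w\in\Wa$, choose a generic line segment from the chamber of $\xi$ to that of $w^{-1}\eta$. Let $\psi_w:\xi\to\eta$ be the composite of the elementary morphisms along it, followed by $w$.

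\begin{prop}
There are embeddings $\cR(\xi,\eta)\subset\Frac(S)\rtimes\Wa$ that take composition to multiplication. For any choice of segments, the $\psi_w$ form a basis of $\cR(\xi,\eta)$ as a left and as a right $S$-module. The same holds for $\cR_\Bbbk$ and $S\otimes\Bbbk$.
\end{prop}

\begin{proof}
The $I_\eta$-orbits on $G/I_\xi$ are affine spaces indexed by $\Wa$. Over the orbit of $w$, the tuples $\nu$ form a vector bundle with fibre $E_\eta\cap E_{w\xi}$. The bivariant group of this stratum lies in even degrees, and is free over $S$ on the fundamental class. So $\cR(\xi,\eta)$ is filtered by the Bruhat order, with these groups as subquotients.

Base change to $\nu=0$ maps $\cR(\xi,\eta)$ to the equivariant homology of $G/I_\xi$, compatibly with composition. By localization, that homology embeds in $\Frac(S)\rtimes\Wa$ as the nil Hecke ring \cite{KK}. The generator indexed by $w$ maps to
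\[
\pm\frac{\prod\bar\beta}{\prod\bar\alpha}\,w+\text{lower terms}.
\]
Here $\beta$ runs over the matter functions with $\beta(w\xi)<0<\beta(\eta)$, and $\alpha$ over the root walls separating $w\xi$ and $\eta$. Hence the map is injective.

Up to sign, the elementary morphisms are the images of fundamental classes: of a closed stratum in cases (1) and (2), and of $\mathbb P^1\times E_\eta$ in case (3). A segment crosses each wall at most once, so $\psi_w$ has the leading term displayed above. Thus the $\psi_w$ form a basis. All denominators are products of the $\bar\alpha$, and the leading coefficients are non-zero over every field. This gives the last claim.
\end{proof}

\subsection{Grading and duality}\label{grading}
The cohomological degree of $\psi_w$ is the sum of $\sd(w\xi,\eta)$ and the relative dimension of the lattices $E_\eta$ and $E_{w\xi}$. This relative dimension does not depend on $w$, because $\Wa$ has no non-zero homomorphism to $\Z$. After a shift depending only on the objects, we therefore get a grading of $\cR$ with
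\[
\deg t_i=2,\qquad\deg\psi_w=\sd(w\xi,\eta).
\]
We call it the \emph{$v$-grading} and write $\dim_v$ for graded dimension. By (\ref{growth}), each $\cR(\xi,\eta)$ is bounded below and has finite rank in each degree. The group $\We$ acts on $\cR$ by conjugation.

Let $\omega(\eta,\xi)$ be the product of the $\bar\beta$ with $\beta(\xi)<0<\beta(\eta)$, divided by the product of those with $\beta(\eta)<0<\beta(\xi)$. This is a $\Wa$-equivariant cocycle. For a term $fw$ of a morphism $\xi\to\eta$, put
\[
(fw)^*=\mathrm{sgn}(w)\,w^{-1}\,\omega(w\xi,\eta)f .
\]
This operation reverses products, fixes $S$, and reverses each elementary morphism up to sign. So it is a degree preserving anti-involution of $\cR$ that fixes the objects.

\section{Rational Cherednik algebras}\label{cherednik}

\subsection{}\label{defH}
Let $\zeta\in k$ be a primitive $m$th root of unity. Let $y_1,\dots,y_n$ be the standard basis of $V$ and $x_1,\dots,x_n$ the dual basis. The group $W$ is generated by the transpositions $s_{ij}$ and the elements $g_i$ that scale $y_i$ by $\zeta$. For $l\in\Z/m$, let $1_{i,l}\in k\langle g_i\rangle$ be the idempotent on which $g_i$ acts by $\zeta^{-l}$. Put $\pi_{ij}=\sum_l1_{i,l}1_{j,l}$ and $s_i=s_{i,i+1}$. The algebra $\sH$ is the quotient of $T(V\oplus V^*)\rtimes W$ by the relations $[x_i,x_j]=[y_i,y_j]=0$ and
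\[
[y_i,x_i]=1-m\kappa\sum_{j\ne i}s_{ij}\pi_{ij}+\sum_l(a_l-a_{l+1})1_{i,l},\qquad
[y_i,x_j]=\kappa\sum_l\zeta^{-l}s_{ij}g_i^{-l}g_j^l\quad(i\ne j).
\]
It is graded by $\deg x_i=1$ and $\deg y_i=-1$. We call this the \emph{Euler grading}. The Verma module $k[V]\otimes\lambda$ is induced from $\lambda$, with the $y_i$ acting by zero.

\subsection{The Dunkl--Opdam operators}\label{DO}
Define
\[
u_i=x_iy_i-m\kappa\sum_{j>i}s_{ij}\pi_{ij}+\sum_la_l1_{i,l},\qquad\Phi=x_ns_{n-1}\cdots s_1,\qquad\Psi=s_1\cdots s_{n-1}y_n .
\]
We recall the standard relations from \cite{DO}, \cite{Gri} and \cite[\S2]{We1}. The $u_i$ and $g_i$ commute and generate the algebra $U$ of polynomial functions on $k^n\times(\Z/m)^n$. The group $\We$ acts on this space. Let $\sigma_i\in\We$ be the simple transpositions, and let $\rho(r_1,\dots,r_n)=(r_2,\dots,r_n,r_1+1)$. Then, for $f\in U$,
\begin{equation}\label{rels}
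s_if-\sigma_i(f)s_i=m\kappa\,\pi_{i,i+1}\frac{f-\sigma_i(f)}{u_{i+1}-u_i},\qquad\Phi f=\rho(f)\Phi,\qquad\Phi\Psi=\sum_l(u_n-a_l)1_{n,l}.
\end{equation}
Write $\Phi\Psi=F^+F^-$, where $F^-=(u_n-a_0)1_{n,0}+\sum_{l\ne0}1_{n,l}$ and $F^+=1_{n,0}+\sum_{l\ne0}(u_n-a_l)1_{n,l}$.

\begin{lem}
There is an embedding $\sH\subset\Frac(U)\rtimes\We$ which is the identity on $U$ and satisfies
\[
s_i=\sigma_i+\frac{m\kappa\,\pi_{i,i+1}}{u_{i+1}-u_i}(1-\sigma_i),\qquad\Phi=F^+\rho,\qquad\Psi=\rho^{-1}F^- .
\]
\end{lem}

\begin{proof}
After inverting the $x_i$, the elements $s_i$ and $\Phi$ generate a copy of $\We$, and the localized algebra is $U\otimes k\We$ by the PBW theorem. Induce the trivial representation of this group. By (\ref{rels}), the action on the resulting module $U$ is given by the stated formulas, with $(F^+,F^-)$ replaced by $(1,F^+F^-)$. In characteristic zero the elements of $\We$ act as linearly independent operators, so these formulas define a homomorphism. By reduction they do so over $k$ too.

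Let $T_i\in\We$ be the $i$th unit translation. For the filtration by degree in the $u_i$, the images of $x_i$, $y_i$ and $s_i$ have leading terms $T_i$, $T_i^{-1}u_i$ and $\sigma_i$. So the PBW basis has linearly independent image. Finally, apply the automorphism of $\Frac(U)\rtimes\We$ that fixes $U$ and $S_n$ and sends $T_n$ to $F^+T_n$.
\end{proof}

\subsection{Integral modules}\label{equiv}
Let $M$ be an Euler graded $\sH$-module and $\br\in\Z^n$. Let $M_\br$ be the space of vectors of degree $\sum r_i$ that are fixed by each $1_{i,r_i}$ and killed by a power of each $u_i-r_i$. It depends only on $\br$ modulo $NQ$. Call $M$ \emph{integral} if these spaces are finite dimensional and span $M$. Fix numbers $1>\varepsilon_1>\dots>\varepsilon_n>0$ and put $\xi(\br)=(\br+\varepsilon)/N$. The next result is a version of Webster's equivalence \cite{We1}, \cite{We2}.

\begin{prop}
The category of integral $\sH$-modules is equivalent to the category of $\cR_k$-modules $M$ such that each $M(\xi)$ is finite dimensional and the $t_i$ act nilpotently on it. Under this equivalence $M_\br=M(\xi(\br))$.
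\end{prop}

\begin{proof}
The completion of $U$ at $\br$ is $\widehat S=k[[t_1,\dots,t_n]]$, with $t_i=u_i-r_i$. The algebra $\sH$ is a union of $U$-bimodules that are finitely generated on each side. Complete the part of $\sH$ of degree $\sum r'_i-\sum r_i$ on the left at $\br'$, and let $\mathcal H(\br,\br')$ be the summand supported at $\br$ on the right. Integral modules are the representations of the category $\mathcal H$ with finite dimensional values \cite{DFO}. This category is generated by $\widehat S$ and the components of $1$, $s_i$, $\Phi$ and $\Psi$.

Suppose that $w\in\We$ has linear part $\bar w$ and that $\br'-w\br=N\mathbf k$ with $\mathbf k\in Q$. Send $w$ to the element $\xi\mapsto\bar w\xi+\mathbf k$ of $\Wa$. For fixed $\br,\br'$ this is a bijection onto $\Wa$, and it respects composition. By Lemma \ref{DO} and the flatness of completion, we obtain embeddings $\mathcal H(\br,\br')\subset\Frac(\widehat S)\rtimes\Wa$. We must show that the image is $\widehat S\otimes_S\cR(\xi(\br),\xi(\br'))$.

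The hyperplanes $N\xi_i\in\Z$ and $N(\xi_i-\xi_j)\in\Z$ include all the walls and cut $\R^n$ into simplices. Each simplex is $S_n$-conjugate to the one containing $\xi(\br)$, for a unique $\br$. So $\cR$ is equivalent to its full subcategory on the $\xi(\br)$. By Proposition \ref{basis}, this subcategory is generated by $S$, the translations by $Q$, and the morphisms that cross one facet and then reorder the coordinates.

The translations are the components of $1$. The $n+1$ facets correspond to $\sigma_1,\dots,\sigma_{n-1},\rho,\rho^{-1}$. We check that the corresponding generators agree up to units of $\widehat S$.

If $r_i\not\equiv r_{i+1}$ modulo $m$, then $s_i=\sigma_i$ and the facet is not on a wall.

If $r_i\equiv r_{i+1}$ modulo $m$, then
\[
s_i-1=\frac{u_i-u_{i+1}-c}{u_i-u_{i+1}}\,(\sigma_i-1).
\]
When $r_i\equiv r_{i+1}$ modulo $N$, the facet is on a root wall. The numerator is a unit because $c\ne0$ in $k$, so we get the morphism \ref{basis}(3). Otherwise the denominator is a unit, and the component from $\br$ to $\br$ lies in $\widehat S$. At $\br'=\sigma_i\br$, the numerator is $t_i-t_{i+1}$ if $r'_i-r'_{i+1}\equiv c$ modulo $N$, and is a unit if not. The first case occurs exactly when a matter function becomes positive, in agreement with \ref{basis}(2).

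Finally, $F^+$ is a unit at $\br$ unless $r_n\equiv h_l$ modulo $N$ for some $l\ne0$, and $F^-$ is a unit unless $r_n\equiv h_0$. In the exceptional cases they equal $t_n$. This again agrees with \ref{basis}(2).
\end{proof}

\subsection{Verma modules}\label{verma}
Since $p>n$, the $W$-module $\lambda$ has a seminormal basis indexed by standard tableaux. In $\Delta(\tau)$, the vector of a tableau has weight $\br$, where $r_i$ is congruent modulo $N$ to $N$ times the content of the box with entry $n+1-i$. (This fixes our labelling of the irreducible modules.) These weights are distinct. By (\ref{rels}), $\Delta(\tau)$ is integral. The space $\Delta(\tau)(\xi_\tau)$ is a line, and a vector $\mathbf 1$ spanning it generates $\Delta(\tau)$.

\begin{prop}
The $\cR_k$-module $\Delta(\tau)$ has a $v$-grading with $\mathbf 1$ in degree zero, and
\[
\dim_v\Delta(\tau)(\eta)=\sum_{\xi\in C_\tau\cap\Wa\eta}v^{\sd(\xi_\tau,\xi)} .
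\]
\end{prop}

\begin{proof}
We first show that $\Delta(\tau)$ vanishes at a point near $o_\tau$ lying just across one facet of $C_\tau$. If an entry of the filling has become negative, then the Euler degree is too small. Otherwise the entries of two adjacent boxes have changed order. In all standard tableaux of shape $\lambda$, the boxes on two adjacent diagonals are filled in the same order. So the resulting weight does not occur in $\lambda$.

By Proposition \ref{basis}, the vectors $\psi_w\mathbf 1$ span $\Delta(\tau)(\eta)$. Suppose that $w^{-1}\eta\notin C_\tau$. Start the segment defining $\psi_w$ so close to $o_\tau$ that it leaves $C_\tau$ near $o_\tau$. Then $\psi_w\mathbf 1=0$ by the previous paragraph. Hence the $\psi_w\mathbf 1$ with $w^{-1}\eta\in C_\tau$ already span.

Count these vectors over all $\eta=\xi(\br)$, for $\br$ modulo $NQ$ of degree $N\hgt(\tau)+j$. They correspond to choices of integers $j_i\ge0$ with sum $j$, together with an increasing filling of $\lambda$ by the $n$ distinct numbers $(j_i+\varepsilon_i)/N$. Their number is $\dim k[V]_j\cdot\dim\lambda$, so they form a basis.

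The kernel of $\cR_k(\xi_\tau,\eta)\to\Delta(\tau)(\eta)$ is therefore spanned by the other $\psi_w$ and by all $\psi_wf$ with $f$ a non-constant monomial. It is homogeneous, and the proposition follows.
\end{proof}

\section{Positivity}\label{positivity}

\subsection{}\label{pos}
By a \emph{primitive idempotent} of $\cR_\Bbbk$ we mean a primitive idempotent of one of the finite dimensional algebras $\cR_\Bbbk(\xi,\xi)_0$. Two of them, $e$ and $e'$, are \emph{equivalent} if $e=\phi'\phi$ and $e'=\phi\phi'$ for some homogeneous morphisms $\phi,\phi'$.

\begin{defn}
The category $\cR_\Bbbk$ is \emph{positive} if the following hold for all primitive idempotents $e$ and $e'$.
\begin{enumerate}
\item The algebra $e\cR_\Bbbk e$ is zero in negative degrees and is $\Bbbk e$ in degree zero.
\item If $e$ and $e'$ are not equivalent, then $\deg\phi+\deg\phi'>0$ for all non-zero homogeneous $\phi\in e'\cR_\Bbbk e$ and $\phi'\in e\cR_\Bbbk e'$.
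\end{enumerate}
\end{defn}

\begin{thm}
For every regular $\bth$, the category $\cR_\C$ is positive.
\end{thm}

The proof occupies this section. We use complex coefficients and drop the subscript $\C$. The conditions are not affected by shifts of the objects, so we use the cohomological grading.

By Proposition \ref{basis}, the category $\cR$ does not change if we add integers to $\theta$ and the $\theta_l$, or if we add one real number to all the $\theta_l$ and all the coordinates. So we assume that
\begin{equation}\label{normal}
\theta_0=1,\qquad0<\theta,\theta_1,\dots,\theta_{m-1}<1 .
\end{equation}
The theorem concerns two objects at a time. Fix two, and let $\xi$ and $\eta$ range over them. After applying an element of $\We$, we may assume that $|\xi|:=\sum_i\lfloor\xi_i\rfloor$ is non-negative for both.

\subsection{Spectral curves}\label{spectral}
For a tuple $\nu$ define
\[
j(\nu)=\val\det(\varphi,\varphi\gamma,\dots,\varphi\gamma^{n-1})\in\Z\cup\{\infty\}.
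\]
This number is $G$-invariant. Let $\nu\in E_\xi$. Then $\gamma$ preserves $\Lambda_\xi(0)$, the vectors $f_l$ lie in $\Lambda_\xi(0)$, and $\varphi(\Lambda_\xi(0))\subset\cO$.

Let $f_0\in\cO[X]$ be the characteristic polynomial of $\gamma$. The coefficient of $X^{n-1}$ in a product is a perfect pairing on $\cO[X]/(f_0)$. Sending $u$ to the functional $h\mapsto\varphi(h(\gamma)u)$ therefore defines a map
\begin{equation}\label{normalform}
\Lambda_\xi(0)\longrightarrow\cO[X]/(f_0)=\cO^n .
\end{equation}
It takes $\gamma$ to $X$, and $\varphi$ to the coefficient of $X^{n-1}$. If $j(\nu)$ is finite, then it is injective with cokernel of length $j(\nu)-|\xi|$. In this \emph{normal form}, $f_1,\dots,f_{m-1}$ are polynomials in $X$ of degree less than $n$. So $\bff=(f_0,\dots,f_{m-1})$ is given by $mn$ coefficients in $\cO$. The construction works with any commutative ring in place of $\cO$.

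Superscripts such as $\le j$ will denote conditions on $j(\nu)$. By (\ref{normalform}), the open substack $\cX_{\eta\xi}^{\le j}$ meets only finitely many Schubert cells. Put
\[
\cR^{\le j}(\xi,\eta)=H^\bullet(\cX_{\eta\xi}^{\le j}\to\cN_\eta^{\le j}),\qquad
\cR^{j}(\xi,\eta)=H^\bullet(\cX_{\eta\xi}^{j}\to\cN_\eta^{\le j}).
\]
Since $j(\nu)$ is $G$-invariant, restriction $\cR\to\cR^{\le j}$ is a functor, and there are exact sequences of $\cR$-bimodules
\begin{equation}\label{exact}
\cR^j\longrightarrow\cR^{\le j}\longrightarrow\cR^{\le j-1},\qquad\text{with }\cR^{\le-1}=0 .
\end{equation}

\begin{lem}
\begin{enumerate}
\item In any given degree, $\cR\to\cR^{\le j}$ is injective for $j\gg0$.
\item Every class of degree $i$ in $\cR^{\le j}$ that lies in the $i$th step of the weight filtration comes from $\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
The remaining terms in the long exact sequence of the restriction are the groups $H^\bullet(\cX_{\eta\xi}^{>j}\to\cN_\eta)$.

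(1) A closed subset of codimension $r$ in the stratum of $w$ contributes only in degrees at least $\deg\psi_w+2r$. By (\ref{growth}), only finitely many $w$ matter in a given degree. For a non-zero polynomial on a lattice, the locus where the valuation exceeds $j$ has codimension tending to infinity with $j$. Apply this to the lattices $E_\eta\cap E_{w\xi}$.

(2) The truncations of $\cN_\eta$ are smooth, so $H^{i+1}(\cX_{\eta\xi}^{>j}\to\cN_\eta)$ has weights at least $i+1$. The boundary map therefore kills the class.
\end{proof}

\subsection{Global models}\label{global}
Fix an integer $J$; from now on $0\le j\le J$. Choose $a$ so large that the conditions $j(\nu)\le j$ and the stacks $\cX_{\eta\xi}^{\le j}$ are defined on the truncations $\cN_{\eta,a}$. Put $a'=a+J+2$. Let $\B$ be the affine space of those $\bff$ whose $mn$ coefficients are polynomials in $z$ of degree less than $a'$. Identify $\A^j$ with the space of monic polynomials $\chi(z)$ of degree $j$, and put
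\[
Z^j=\B\times\A^j,\qquad\iota:Z^j_0=\B\times\{z^j\}\hookrightarrow Z^j .
\]

Consider a $\C[z]$-submodule $\cV(0)\subset\C[z]^n$ of colength $j-|\xi|$, together with a full flag in $\cV(0)/z\cV(0)$. These data define a filtration $\cV(r)$, $r\in\R$, which has the same jumps as $\Lambda_\xi$ and satisfies $\cV(r+1)=z\cV(r)$. Let $M^j_\xi$ be the scheme of pairs $(\bff,\cV)$ with $\bff\in\B$ such that, identifying $\C[z]^n$ with $\C[z,X]/(f_0)$,
\begin{equation}\label{conditions}
X\cV(r)\subset\cV(r+\theta)\ \text{ for all }r,\qquad f_l\in\cV(\theta_l)\quad(1\le l<m).
\end{equation}
Let $\chi$ be $z^{|\xi|}$ times the characteristic polynomial of $z$ on $\C[z]^n/\cV(0)$. Then $(\bff,\cV)\mapsto(\bff,\chi)$ is a projective morphism $\mu_\xi:M^j_\xi\to Z^j$. Put $M^j_{\xi,0}=\mu_\xi^{-1}(Z^j_0)$.

Completion at $z=0$ gives a map $M^j_\xi\to\cN_\xi$, under which $j(\nu)$ is the order of vanishing of $\chi$ at $0$. So the image lies in $\cN_\xi^{\le j}$, and the preimage of $\cN^j_\xi$ is $M^j_{\xi,0}$. Since $\chi\,\C[z]^n\subset\cV(0)$, we have the following, for any $r\ge0$.
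\begin{quote}
$(*)$ Changing $\bff$ by a multiple of $z^{r+2}\chi$ preserves (\ref{conditions}) and does not change $\nu$ modulo $z^rE_\xi$.
\end{quote}

\begin{lem}
The map $M^j_\xi\to\cN_{\xi,a}$ is smooth. Its fibres over $\cN^j_{\xi,a}$ are non-empty and acyclic.
\end{lem}

\begin{proof}
Let $R\to\bar R$ be a surjection of Artinian local $\C$-algebras. Take an $\bar R$-point of $M^j_\xi$ and a lift to $R$ of its image in $\cN_{\xi,a}$. In a basis of $\cV(0)$ adapted to the flag, the point is given by a tuple $\bar\nu$ with entries in $\bar R[z]$. The conditions on this tuple say that each entry is divisible by a certain power of $z$. So it lifts to such a tuple over $R[z]$, with the prescribed truncation.

Put the lift in normal form. The map (\ref{normalform}) is injective modulo the maximal ideal, so its cokernel is finite and flat over $R$. We obtain a lift $(\bff,\cV)$ that satisfies everything except the bound on the degree of $\bff$. Replace $\bff$ by its remainder modulo the monic polynomial $z^{a'-j}\chi$. This changes nothing over $\bar R$, and by $(*)$ it gives the required lift. Hence the map is smooth.

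The normal form identifies $\cN^j_\xi$ with the space of pairs consisting of $\bff\in\cO^{mn}$ and a filtration satisfying (\ref{conditions}) with $\cV(0)\subset\cO^n$ of colength $j-|\xi|$. By $(*)$ this space is $M^j_{\xi,0}\times z^{a'}\cO^{mn}$, and its map to $\cN^j_{\xi,a}$ factors through $M^j_{\xi,0}$. The fibres of $\cN^j_\xi\to\cN^j_{\xi,a}$ are quotients of pro-affine spaces by pro-unipotent groups. The second claim follows.
\end{proof}

\subsection{}\label{functor}
Define
\[
K^j_\xi=\mu_{\xi*}\C[\dim\B+(2-m)j].
\]
By Lemma \ref{global}, $M^j_\xi$ is smooth. By the decomposition theorem \cite{BBD}, \cite{Sai}, the complex $K^j_\xi$ is therefore a sum of shifts of simple perverse sheaves, and it underlies a sum of shifts of pure Hodge modules.

\begin{prop}
The assignment $\xi\mapsto K^j_\xi$ extends to a graded functor on $\cR^{\le j}$, and hence on $\cR$. There is an isomorphism
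\[
\cR^j(\xi,\eta)\cong\Hom^\bullet(\iota^*K^j_\xi,\iota^!K^j_\eta)
\]
of $\cR$-bimodules and of mixed Hodge structures. The resulting map to $\Hom^\bullet(K^j_\xi,K^j_\eta)$ is composition with the adjunction morphisms.
\end{prop}

\begin{proof}
Let $\mathcal C_{\eta\xi}=M^j_\eta\times_{\cN_\eta}\cX_{\eta\xi}$. A point of it is a pair $(\bff,\cV)$ together with a second compatible filtration at $z=0$. By (\ref{normalform}), modifying $\cV$ at $0$ by this filtration gives a point of $M^j_\xi$ with the same $\bff$ and $\chi$. Thus $\mathcal C_{\eta\xi}$ is the subvariety of $M^j_\eta\times_{Z^j}M^j_\xi$ on which the two submodules agree away from $0$.

Let $\mathsf t$ and $\mathsf s$ be its projections to $M^j_\eta$ and $M^j_\xi$. A class of degree $i$ in $\cR^{\le j}(\xi,\eta)$ pulls back to an element of
\[
H^i(\mathcal C_{\eta\xi}\to M^j_\eta)=\Hom(\mathsf s^*\C,\mathsf t^!\C[i]).
\]
This is a cohomological correspondence over $Z^j$, so it induces a map $K^j_\xi\to K^j_\eta[i]$. Pull-back commutes with products and push-forwards, so composition in $\cR^{\le j}$ becomes composition of correspondences. The latter induces composition of maps; cf.\ \cite[\S8.6]{CG}.

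Pull-back along a smooth map commutes with exceptional inverse images. If the map also has acyclic fibres, then pull-back preserves the cohomology of constructible complexes. Lemma \ref{global} therefore identifies $\cR^j(\xi,\eta)$ with the bivariant group, over $M^j_\eta$, of the part of $\mathcal C_{\eta\xi}$ lying over $Z^j_0$. There both submodules equal $\C[z]^n$ away from $0$, so this part is the whole fibre product. By base change,
\[
H^\bullet(M^j_{\eta,0}\times_\B M^j_{\xi,0}\to M^j_\eta)=\Hom^\bullet(\iota^*K^j_\xi,\iota^!K^j_\eta).
\]
The compatibilities follow as above, for correspondences supported over $Z^j_0$.
\end{proof}

Write the total perverse cohomology of $K^j_\xi$ as $\cP_\xi\oplus\cP'_\xi$, where $\cP_\xi$ is the sum of the simple summands supported on $Z^j_0$ and $\cP'_\xi$ is the sum of the others.

\begin{cor}
Every homogeneous map $\cP_\xi\to\cP_\eta$, extended by zero, is induced by an element of $\cR(\xi,\eta)$. If $e$ is a primitive idempotent and $eK^j_\xi$ has a non-zero summand supported on $Z^j_0$, then $eK^j_\xi$ is a shift of a simple perverse sheaf.
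\end{cor}

\begin{proof}
Decompose $K^j_\xi$ and $K^j_\eta$ into shifts of pure Hodge modules, separating those supported on $Z^j_0$. The maps $\cP_\xi\to\cP_\eta$ of degree $i$ then form a summand of $\Hom^i(\iota^*K^j_\xi,\iota^!K^j_\eta)$ which is pure of weight $i$. By the proposition and Lemma \ref{spectral}(2), they come from $\cR$.

In particular, the projection of the perverse cohomology of $eK^j_\xi$ onto a simple summand of $e\cP_\xi$ comes from $(e\cR e)_0$. This ring is local, so its image has no idempotents other than $0$ and $1$.
\end{proof}

\subsection{Points away from the origin}\label{vacuum}
Let $Y^j$ be the variety of pairs $(\bff,\mathcal I)$, where $\bff\in\B$ and $\mathcal I\subset\C[z,X]$ is an ideal of colength $j$ containing $f_0,\dots,f_{m-1}$. The characteristic polynomial of $z$ on the quotient defines a projective map $\mu:Y^j\to Z^j$.

\begin{lem}
The complex $\mathcal Y^j=\mu_*\C[\dim\B+(2-m)j]$ is perverse.
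\end{lem}

\begin{proof}
Consider the open subset of $\mathrm{Hilb}^j(\A^2)$ on which $1,X,\dots,X^{n-1}$ generate the quotient over $\C[z]$. Over it, $Y^j$ is a bundle of affine subspaces of $\B$ of codimension $mj$, and elsewhere its fibres are empty. So $Y^j$ is smooth of dimension $\dim\B+(2-m)j$.

The Hilbert--Chow morphism is semismall \cite[Chapter 6]{Nak}; that is, the pairs of ideals with the same cycle form a variety of dimension $2j$. For each pair, the $\bff$ lying in both ideals have codimension at least $mj$. Hence $Y^j\to\B\times\mathrm{Sym}^j\A^2$ is semismall. Its image is finite over $Z^j$, because the cycle lies on the curve $f_0=0$, which is finite over the $z$-line.
\end{proof}

\begin{prop}
Let $e\in\cR(\xi,\xi)_0$ be an idempotent and $s\in\Z$. If $eK^{j'}_\xi[s]$ is perverse for all $j'<j$, then $eK^j_\xi[s]$ is perverse on $Z^j\setminus Z^j_0$. Moreover, $eK^j_\xi$ vanishes on this open set if and only if $eK^{j'}_\xi=0$ for all $j'<j$.
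\end{prop}

\begin{proof}
Let $j=j'+j''$ with $j''>0$. Let $\Omega\subset\A^{j'}\times\A^{j''}$ be the set of pairs $(\chi',\chi'')$ with $\chi''$ prime to $z\chi'$. Multiplication defines an \'etale map $\B\times\Omega\to Z^j$, and as $j'$ varies these maps cover $Z^j\setminus Z^j_0$.

Over $\B\times\Omega$, the Chinese remainder theorem identifies $M^j_\xi$ with $M^{j'}_\xi\times_\B Y^{j''}$. The second factor does not affect the completion at $0$. So the map to $\cN_\xi$, the correspondences $\mathcal C_{\xi\xi}$ and the classes on them are all pulled back from the first factor. On $\B\times\Omega$ we therefore have
\[
eK^j_\xi\cong eK^{j'}_\xi\otimes\mathcal Y^{j''}[-\dim\B].
\]
By $(*)$, the complex $K^{j'}_\xi$ is pulled back from the vector bundle over $\A^{j'}$ that records $\bff$ modulo $z^2\chi'$. This pull-back functor is fully faithful, so the summand $eK^{j'}_\xi$ is also a pull-back. Similarly, $\mathcal Y^{j''}$ is pulled back from the bundle that records $\bff$ modulo $\chi''$.

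Since $a'\ge j+2$, the map from $\B\times\Omega$ to the product of these two bundles, restricted to $\Omega$, is smooth and surjective. The right hand side above is thus the pull-back of an external product, with the shift that preserves perversity. Both claims now follow from the lemma.
\end{proof}

\subsection{}\label{proofpos}
We can now combine the layers.

\begin{proof}[Proof of Theorem \ref{pos}]
Let $e$ and $e'$ be primitive idempotents at $\xi$ and $\eta$. Each assertion involves only finitely many degrees at a time. By Lemma \ref{spectral}(1), we may choose $J$ so that $\cR\to\cR^{\le J}$ is injective in these degrees and in degree zero. For such a degree $i$, (\ref{exact}) and Proposition \ref{functor} give
\begin{equation}\label{bound}
\dim(e'\cR e)_i\le\sum_{j=0}^J\dim\Hom(\iota^*eK^j_\xi,\iota^!e'K^j_\eta[i]).
\end{equation}
Taking $e'=e$ and $i=0$, we see that some $eK^j_\xi$ is non-zero. Let $j(e)$ be the least such $j$. By Proposition \ref{vacuum}, $eK^{j(e)}_\xi$ is supported on $Z^{j(e)}_0$. By Corollary \ref{functor}, there is an integer $s(e)$ such that $eK^{j(e)}_\xi[s(e)]$ is a simple perverse sheaf. Put $P^j=eK^j_\xi[s(e)]$.

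We claim that for $j>j(e)$ the complex $P^j$ is perverse and has no summand supported on $Z^j_0$. By induction and Proposition \ref{vacuum}, it is perverse and non-zero away from $Z^j_0$. By Corollary \ref{functor}, it then has no summand supported on $Z^j_0$. It is a sum of shifts of simple perverse sheaves, so it is perverse. This proves the claim. For $j>j(e)$ we conclude that
\[
\iota^*P^j\in{}^pD^{\le-1},\qquad\iota^!P^j\in{}^pD^{\ge1}.
\]
Define $P'^{\,j}$ from $e'$ in the same way. The $j$th term of (\ref{bound}) is the dimension of
\[
\Hom\bigl(\iota^*P^j,\iota^!P'^{\,j}[i+s(e)-s(e')]\bigr).
\]
This vanishes if $i<s(e')-s(e)$. If $i=s(e')-s(e)$, then it vanishes unless $j=j(e)=j(e')$ and $P^j\cong P'^{\,j}$, in which case it is one dimensional. Taking $e'=e$ proves (1).

In the exceptional case, lift the isomorphism and its inverse by Corollary \ref{functor}. The two composites are not nilpotent, so they are units of the local rings $(e\cR e)_0$ and $(e'\cR e')_0$. Hence $e$ and $e'$ are equivalent. For inequivalent $e,e'$ we therefore have $\deg\phi>s(e')-s(e)$ and $\deg\phi'>s(e)-s(e')$. This proves (2).
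\end{proof}

\section{Characters}\label{characters}

\subsection{Reduction modulo $p$}\label{reduction}
We return to the $v$-grading.

\begin{prop}
There is a number $p_0(m,n)\ge\max(m,n)$ such that $\cR_k$ is positive for every regular $\bth$ and every $p>p_0$.
\end{prop}

\begin{proof}
Assume (\ref{normal}). Every generic point is $\We$-conjugate to one in $(0,1)^n$. As such a point $\xi$ and the parameter $\bth$ vary, only finitely many pairs $(I_\xi,E_\xi)$ occur. The morphism spaces depend only on these pairs. So there are only finitely many categories $\cR$ to consider, and we may fix one.

By Theorem \ref{pos}, $\cR$ is positive over $\overline{\mathbb Q}$. For one object in each $\We$-orbit of chambers, decompose the identity into primitive idempotents, and transport these decompositions by $\We$. By (\ref{growth}), there are only finitely many equivalent pairs among these idempotents, up to the action of $\We$ and the isomorphisms \ref{basis}(1). So the idempotents, and morphisms realizing the equivalences, are defined over a ring of algebraic integers with one integer inverted.

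Reduce at a prime not dividing this integer. Each graded piece of $e'\cR e$ is a summand of a free module of finite rank, so its dimension is unchanged. The reduced idempotents therefore satisfy (1), and in particular are primitive. Every primitive idempotent of $\cR_k$ is conjugate to one of them. Reductions that are inequivalent come from inequivalent idempotents, so (2) holds as well.
\end{proof}

\subsection{The character formula}\label{formula}
From now on $p>p_0$.

\begin{proof}[Proof of Theorem \ref{main}]
Grade $\Delta(\tau)$ as in Proposition \ref{verma}. The kernel of $\Delta(\tau)\to L(\tau)$ is the largest submodule vanishing at $\xi_\tau$, so it is $v$-graded. Hence $L(\tau)$ is $v$-graded.

Use the anti-involution of \ref{grading} to form the dual of $L(\tau)$. It is a simple integral module with the same weight multiplicities, so it is isomorphic to $L(\tau)$. Both modules are generated by a line of degree zero at $\xi_\tau$, so the isomorphism preserves degrees. Thus
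\[
\sB'_{\sigma\tau}=\dim_vL(\tau)(\xi_\sigma)
\]
is invariant under $v\mapsto v^{-1}$. The matrix $\sB'$ is unitriangular by Lemma \ref{cones}.

Choose a primitive idempotent $e_\tau$ at $\xi_\tau$ that does not kill the line $L(\tau)(\xi_\tau)$. It is unique up to conjugation in degree zero, and $\cR_ke_\tau$ has $L(\tau)$ as its only graded simple quotient. So the $e_\tau$ are pairwise inequivalent. By self-duality, $e_\tau^*$ is conjugate to $e_\tau$. Hence
\begin{equation}\label{symmetric}
\dim_ve_\sigma\cR_ke_\tau=\dim_ve_\tau\cR_ke_\sigma .
\end{equation}
By Proposition \ref{reduction}, it follows that $e_\sigma\cR_ke_\tau$ lies in strictly positive degrees when $\sigma\ne\tau$.

A non-zero $v$-graded module whose Euler degrees are bounded below receives a non-zero map from some $\Delta(\sigma)$, and hence a homogeneous one. So the $v$-graded composition factors of $\Delta(\tau)$ are shifts of the $L(\sigma)$. Their graded multiplicities are $\sD'_{\sigma\tau}=\dim_ve_\sigma\Delta(\tau)$, and these form a unitriangular matrix. Since $\Delta(\tau)$ is a quotient of $\cR_ke_\tau$, we have $\sD'_{\sigma\tau}\in v\Z_{\ge0}[v]$ for $\sigma\ne\tau$.

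Proposition \ref{verma} now gives $\sT=\sB'\sD'$. By the uniqueness in \ref{recursion}, $\sD'=\sD$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main}]
Inverting $\sD(1)$ gives the formula for $\ch L(\tau)$. Both $\ch L(\tau)$ and $(\ch k[V])^{-1}=\sum_i(-q)^i[\bigwedge^iV^*]$ are Laurent polynomials, so the sum is finite. For the dimension, replace each representation by its dimension, put $q=e^s$ and let $s\to0$.
\end{proof}

\subsection{Koszulity}\label{koszul}
Take $e_{(\lambda,d)}$ to be the translate of $e_{(\lambda,0)}$ by $d\be_1$. Using these translations to compose, we obtain an algebra
\[
A=\bigoplus_{\lambda,\mu,d}e_{(\mu,d)}\cR_ke_{(\lambda,0)}.
\]
By \ref{formula} it is non-negatively graded, and $A_0$ is spanned by the $e_{(\lambda,0)}$. By (\ref{growth}) its graded pieces are finite dimensional. Theorem \ref{koszulintro} is a consequence of the next proposition, since the Yoneda algebra of a Koszul algebra is Koszul. The last step of the proof is an argument of Kaledin, also used in \cite{BeM}.

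\begin{prop}
The algebra $A$ is Koszul, and $\Ext_A^\bullet(A_0,A_0)\cong\Ext^\bullet_{\sH}(L,L)$.
\end{prop}

\begin{proof}
Let $e$ be a primitive idempotent. The graded simple quotient of $\cR_ke$ is killed by every primitive idempotent that is not equivalent to $e$. By (\ref{growth}), it therefore corresponds to a finite dimensional $\sH$-module, and so is a shift of some $L(\tau)$. Thus $e$ is equivalent to $e_\tau$.

It follows that finite dimensional integral $\sH$-modules are the same as finite dimensional nilpotent $A$-modules graded by $d$. On both sides, the injective hulls of the simple modules are unions of such modules. For $A$ they are the graded duals of projective modules. For $\sH$ this follows from the Artin--Rees lemma, because $\sH$ is finite over its centre and integral modules have no extensions with the other graded simple modules. So the two Yoneda algebras agree.

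The algebra $\sH$ has finite global dimension and is a symmetric Frobenius extension of a central polynomial algebra in $2n$ variables; see \cite{BGS} and \cite[\S3.3]{BM}. It is therefore Calabi--Yau of dimension $2n$ \cite[Theorem 3.2]{IR}. So $\Ext^{2n}(L(\lambda),L(\lambda))$ is a line, and the Yoneda product
\begin{equation}\label{CY}
\Ext^i(L(\lambda),L(\mu))\times\Ext^{2n-i}(L(\mu),L(\lambda))\longrightarrow\Ext^{2n}(L(\lambda),L(\lambda))
\end{equation}
is a perfect pairing. Grade the Ext groups by the degrees of the generators in a minimal resolution over $A$. Let $\ell_\lambda$ be the degree of this line. We show that $\ell_\lambda=2n$.

The graded Cartan matrix $\mathsf C(v)$ of $A$ is symmetric by (\ref{symmetric}). It is indecomposable, because there is only one block \cite[Theorem 1.2]{BM}. Its inverse $\mathsf E(v)$ is the matrix of graded Euler characteristics of the Ext groups. By (\ref{CY}),
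\[
\mathsf E_{\lambda\mu}(v)=v^{\ell_\lambda}\mathsf E_{\mu\lambda}(v^{-1}).
\]
Hence all the $\ell_\lambda$ are equal, say to $\ell$, and $\mathsf C(v^{-1})=v^\ell\mathsf C(v)$ as rational functions. Fix a generic $\xi$ and put
\[
h(v)=\sum_d\dim_v\cR_k(\xi,\xi+d\be_1)=(1-v^2)^{-n}\sum_{w\in\We}v^{\sd(w\xi,\xi)} .
\]
Decomposing the identity of $\xi$ expresses $h$ as a combination of the entries of $\mathsf C$. The coefficients are invariant under $v\mapsto v^{-1}$, because the $L(\tau)$ are self-dual. So $h(v^{-1})=v^\ell h(v)$.

For $w\in S_n$ and $\mathbf k\in\Z^n$, the number $\sd(w\xi+\mathbf k,\xi)$ is a combination of absolute values of affine functions of $\mathbf k$. Its difference with $m\|\mathbf k\|_1$ is bounded, and is odd in $\mathbf k$ outside a bounded neighbourhood of finitely many hyperplanes. Put $v=e^{-s}$. As $s\to0^+$, the sum over $\We$ is therefore $n!\,(2/ms)^n(1+O(s^2))$. Thus $h(e^{-s})$ is a constant multiple of $s^{-2n}(1+ns+O(s^2))$, which forces $\ell=2n$.

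Since $A$ is positively graded, $\Ext^i$ lies in degrees at least $i$. Applying this to $\Ext^{2n-i}$ and using (\ref{CY}), we see that $\Ext^i$ also lies in degrees at most $i$. Hence $A$ is Koszul.
\end{proof}

\end{document}
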